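\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Zd}{\mathbb Z^d}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\M}{\mathbf M}
\newcommand{\bx}{\mathbf x}
\newcommand{\cC}{\mathcal C}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pk}{\P_{k\text{-}\mathrm{IIC}}}
\newcommand{\Piic}{\P_{1\text{-}\mathrm{IIC}}}
\newcommand{\sT}{\mathsf T}\newcommand{\sJ}{\mathsf J}
\newcommand{\sR}{\mathsf R}\newcommand{\sW}{\mathsf W}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Multi-infinite incipient clusters under the triangle condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study critical percolation on $\Zd$ conditioned on $k$ disjoint connections from the origin to distant points. For finite-range models we prove that the conditioned measures converge as soon as the triangle diagram is finite. The case $k=2$ is the bi-infinite incipient cluster of Cabezas, Fribergh, Heydenreich and J\'arai. Long-range models are covered in an averaged form, and pointwise if their two-point function is regular. The proof rests on a Liouville theorem and needs no small parameter. It also shows that, for finite-range models in dimension $d>6$, the triangle condition is equivalent to the asymptotics $\tau(x)\sim A|x|^{2-d}$.
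\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\bf Percolation.}
Fix a kernel $D\colon\Zd\to[0,1]$ of total mass one that vanishes at the origin $o$. We assume that it is invariant under $x\mapsto-x$ and under rotations by 90 degrees, and that its support generates $\Zd$. A pair $\{x,y\}$ with $D(y-x)>0$ is a \emph{bond}. Under $\P_p$ bonds are occupied independently, with probabilities $pD(y-x)$. Put
\[
\tau_p(x,y)=\tau_p(y-x)=\P_p(x\lr y),\qquad \chi(p)=\sum_x\tau_p(x),\qquad p_c=\sup\{p:\chi(p)<\infty\}.
\]
The subscript is omitted when $p=p_c$. The cluster of $x$ is $\cC(x)$.

\medskip
\paragraph{\bf Finite-range and long-range percolation.}
Let $\Delta\le\infty$ be the number of bonds at a vertex. The model has \emph{finite range} if $\Delta<\infty$, as do the nearest-neighbour and the uniform spread-out models. Otherwise we call it \emph{long-range}.

\subsection{Assumptions}
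Let $\nabla=\tau*\tau*\tau$. Our standing assumption is the \emph{triangle condition}
\begin{equation}\label{tri}
\nabla(o)<\infty .
\end{equation}
The diagram need not be small. Condition \eqref{tri} forces $p_cD<1$, and by \cite{AN,BA} it implies
\begin{equation}\label{known}
\chi(p)\asymp\frac1{p_c-p},\qquad \P(|\cC(o)|\ge n)\le\frac C{\sqrt n},\qquad \nabla(x)\le\nabla(o),\qquad\lim_{|x|\to\infty}\nabla(x)=0 .
\end{equation}
For pointwise statements about long-range models we also assume that
\begin{equation}\label{reg}
D(x)\le C|x|^{-d}\quad\text{and}\quad\tau(x)\asymp t(|x|),\qquad\text{$t$ regularly varying with index in $(-d,0)$.}
\end{equation}
For example, take the model with bond probabilities $1-\exp(-\beta_c|x|^{-d-\alpha})$, where $0<\alpha<\min\{1,d/3\}$. There $\tau(x)\asymp|x|^{\alpha-d}$ by \cite{Hu24}, so \eqref{tri} and \eqref{reg} both hold.

\subsection{Incipient infinite cluster}
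Kesten \cite{K} constructed the incipient infinite cluster (IIC) in the plane. In high dimensions, van der Hofstad and J\'arai \cite{HJ} obtained it by the lace expansion. Heydenreich, van der Hofstad and Hulshof \cite{HHH} obtained it as a subcritical limit when the triangle diagram is close to one, also for long-range models. Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS} gave a construction for finite range and $d>6$ that needs only $\tau(x)\asymp|x|^{2-d}$.

Cabezas, Fribergh, Heydenreich and J\'arai \cite{CFHJ} constructed the \emph{bi-infinite} incipient cluster by conditioning on two disjoint arms. They assume $d>6$, the bound $D*\tau\le C\tau$, a condition that makes the lace expansion converge, and
\begin{equation}\tag{A}\label{A}
\tau(x)\sim A|x|^{2-d}\quad\text{as $|x|\to\infty$, for some }A\in(0,\infty).
\end{equation}
Blanc-Renaudie and Hutchcroft \cite{BRH} constructed $k$-arm measures for general $k$ in finite range; see also \cite{CCHS2} for related work on $k$-point functions. Their inputs are \eqref{A} and the \emph{two-blob property}: for cylinder events $F$ and $G$, with $G_x$ the translate of $G$ by $x$,
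\begin{equation}\tag{B}\label{B}
\P(F\cap G_x\mid o\lr x)\longrightarrow\Piic(F)\,\Piic(G)\quad\text{as }|x|\to\infty .
\end{equation}
Here $\Piic$ is the usual IIC measure. They verify \eqref{B} by the lace expansion, and remark that it should follow from \eqref{A} by the methods of \cite{CCHS}. Blanc-Renaudie \cite{BR} derives \eqref{A} from a bound $\tau_{p_0}(x)\le C|x|^{2-d}$ at a single $p_0$ that is close enough to $p_c$ in terms of $C$. Under \eqref{A} he also obtains sharp asymptotics for $\chi$ and for the radius of gyration $\xi$, defined by $\xi(p)^2=\chi(p)^{-1}\sum_x|x|^2\tau_p(x)$.

\subsection{Main results}
For $\bx=(x_1,\dots,x_k)$ let $E(\bx)=\{o\lr x_1\}\circ\dots\circ\{o\lr x_k\}$ be the event that $o$ is joined to $x_1,\dots,x_k$ by bond-disjoint occupied paths.

\begin{theorem}\label{main}
Assume \eqref{tri}, and let $k\le\Delta$ be a positive integer. There is a probability measure $\Pk$, under which the origin has $k$ bond-disjoint infinite occupied paths, such that the following holds for every cylinder event $F$.
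\begin{itemize}
\item[(i)] For every kernel $D$,
\[
\Pk(F)=\lim_{p\uparrow p_c}\frac{\sum_{\bx}\P_p(F\cap E(\bx))}{\sum_{\bx}\P_p(E(\bx))}.
\]
\item[(ii)] If $D$ has finite range, or if \eqref{reg} holds, then
\[
\Pk(F)=\lim\P(F\mid E(\bx))
\]
as all $|x_i|$ and all $|x_i-x_j|$, $i\ne j$, tend to infinity. Moreover $\P(E(\bx))/\prod_i\tau(x_i)$ tends to a positive constant, and \eqref{B} holds.
\end{itemize}
\end{theorem}

The bound $k\le\Delta$ is clearly necessary. For finite range, part (ii) relies on our second result.

\begin{theorem}\label{two}
Assume \eqref{tri} and finite range. Then $d\ge6$, the product $(p_c-p)\chi(p)$ has a positive limit as $p\uparrow p_c$, and $\tau(x)\sim|x|^{2-d}\ell(|x|)$ for a slowly varying function $\ell$. If $d>6$, then $\ell$ and $(p_c-p)\xi(p)^2$ have positive finite limits. In particular, for $d>6$ the triangle condition is equivalent to \eqref{A}.
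\end{theorem}

\subsection{Motivation for this work}
The authors of \cite{CFHJ} ask whether \eqref{A} alone suffices for their theorem, and whether even the strong (small) triangle condition does, so that long-range models are included. Theorem \ref{main} shows that the ordinary triangle condition suffices, in the forms stated there and for any number of arms. It applies to the nearest-neighbour model for $d\ge11$ \cite{FH}.

The triangle condition is the classical criterion for mean-field behaviour, but to our knowledge it was not known to determine the decay of $\tau$. Our two theorems show that it implies both \eqref{A} and \eqref{B} for finite range and $d>6$. Hence the super-Brownian limit of \cite{BRH} and the random walk limit of \cite{CCF}, which are proved under these two hypotheses, hold on the lattices considered there under \eqref{tri} alone.

\subsection{Contribution and strategy of proof}
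Any limit of one-arm conditionings extends to an infinite measure that is invariant under resampling finitely many bonds. We call such measures \emph{arm measures}. The central step is a Liouville theorem: there is only one of them, up to a constant factor. To prove it we bound from below the overlap of two arm measures at the $n$-th pivotal bond, using the diagram and the local modification of Aizenman and Newman \cite{AN}. We then argue as in the Choquet--Deny theorem.

Several arms are reduced to one by exploring them in independent configurations. With two arms this gives $\partial_p\tau_p=\kappa\,\tau_p*\tau_p+o(\chi^2)$ in $\ell^1$, from which we extract the decay of $\tau$. Asymptotic differential equations were used in a similar spirit for long-range models by Hutchcroft \cite{Hu25}. To show that $\ell$ converges we use a matrix version of the equation that remembers the cluster near each endpoint. This is close to the Markov chain of clusters in \cite{BR}; our spectral gap comes from the Liouville theorem.

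\subsection{Open problems}
We do not exclude that a finite-range model satisfies \eqref{tri} in $d=6$, although this is not expected. We do not know the weakest substitute for \eqref{reg} in Theorem \ref{main}(ii), and we give no rate of convergence there. Verifying \eqref{tri} for the nearest-neighbour model in $7\le d\le10$ remains open.

\subsection{Organisation}
Section \ref{s:fact} factorises the backbone probability, starting from a one-arm statement. Section \ref{s:conv} deduces Theorem \ref{main}. Section \ref{s:arm}, which uses no result of the other sections, proves the one-arm statement. Section \ref{s:two} proves Theorem \ref{two} and does not use Section \ref{s:conv}.

We write $B_r=[-r,r]^d\cap\Zd$. ``Disjoint'' paths are bond-disjoint, and a connection \emph{off} $U$ uses no vertex of $U$. A bond \emph{leaves} $U$ if exactly one of its ends is in $U$. Configurations are locally finite, so the set $\omega|_R$ of occupied bonds touching $B_R$ takes countably many values. We use the Harris and BK inequalities \cite{G} freely. The constants $c,C$ may change from line to line.

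\section{Factorisation of the backbone probability}\label{s:fact}

\subsection{Target sequences}
The following notion covers both limits in Theorem \ref{main}.

\begin{definition}
A \emph{target sequence} consists of parameters $p_n\le p_c$ tending to $p_c$ and weights $\phi_n\colon\Zd\to[0,\infty)$ tending to zero pointwise, such that $h_n=\tau_{p_n}*\phi_n$ satisfies
\begin{equation}\label{T1}
\sup_v\limsup_n h_n(v)<\infty,\qquad\lim_{L\to\infty}\limsup_n\sum_{|y|>L}D(y)h_n(v+y)=0\quad\text{for all }v .
\end{equation}
Target sequences $\phi^1_n,\dots,\phi^k_n$ with the same $p_n$ are \emph{compatible} if, for $i\ne j$ and all $u,v$,
\begin{equation}\label{T2}
\lim_{R\to\infty}\limsup_n\sum_{a}\sum_{w\notin B_R}\tau(u,a)h_n^i(a)\,\tau(a,w)\,h_n^j(w)\tau(w,v)=0 .
\end{equation}
\end{definition}

\begin{lemma}\label{examples}
The following are compatible target sequences.
\begin{itemize}
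\item[(a)] $p_n\uparrow p_c$ and $\phi_n^i\equiv1/\chi(p_n)$.
\item[(b)] Any $p_n\le p_c$ tending to $p_c$, and $\phi^i_n=\delta_{x^i_n}/t(|x_n^i|)$. Here all $|x_n^i|$ and $|x_n^i-x_n^j|$, $i\ne j$, diverge, and the upper bounds in \eqref{reg} are assumed.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) we have $h_n\equiv1$, and \eqref{T2} is a tail of the convergent sum $\nabla(u-v)$.

For (b), drop the index $i$ and let $-\gamma$ be the index of $t$. For large $n$ we have $h_n(w)\le C_\eps$ whenever $|w-x_n|\ge\eps|x_n|$. By Karamata's theorem, the remaining $w=v+y$ contribute at most
\[
\frac{C|x_n|^{-d}}{t(|x_n|)}\sum_{|z|\le\eps|x_n|}\tau(z)\le C\eps^{d-\gamma}+o(1)
\]
to the sum in \eqref{T1}. This proves \eqref{T1}. Next, as in the H-reduction of \cite{CFHJ},
\[
\tau(u,a)h_n(a)\le C\big(\tau(u,a)+\tau(a,x_n)\big)\qquad\text{for large }n .
\]
Indeed, $h_n(a)\le C$ if $|a-x_n|\ge|x_n|/2$, and otherwise $\tau(u,a)\le Ct(|x_n|)$. So the sum in \eqref{T2} is at most a constant times a tail of $\nabla(u-v)$ plus $\nabla(x^i_n-v)+\nabla(u-x_n^j)+\nabla(x_n^i-x_n^j)$. The last three terms vanish by \eqref{known}.
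\end{proof}

\subsection{Factorising the first arm}
The next statement is proved in Section \ref{s:arm}.

\begin{proposition}\label{onearm}
There is a translation invariant measure $\M$ on configurations with $\M(o\lr\infty)=1$ and the following properties.
\begin{itemize}
\item[(i)] $\M$-almost everywhere, every finite set is contained in a finite set that is left by at most one occupied bond.
\item[(ii)] For every target sequence, finite set $S$, radius $R$ and cylinder event $G$,
\[
\sum_x\phi_n(x)\sum_\eta\Big|\P_{p_n}\big(S\lr x,\,G_x,\,\omega|_R=\eta\big)-\P_{p_n}(o\lr x,\,G_x)\,\M\big(S\lr\infty,\,\omega|_R=\eta\big)\Big|\to0 .
\]
\end{itemize}
\end{proposition}

\subsection{Factorising the further arms}
Besides $E(\bx)$ we need the event that appears in Russo's formula,
\[
H_y(x_1,x_2)=\{o\lr x_1\}\cap\{y\lr x_2\}\cap\{o\not\lr y\}.
\]

\begin{proposition}\label{karm}
For every $k$ and cylinder event $F$ there is a number $\Psi_k(F)$ such that, for all compatible target sequences,
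\begin{equation}\label{fact}
\sum_{\bx}\prod_i\phi_n^i(x_i)\,\Big|\P_{p_n}(F\cap E(\bx))-\Psi_k(F)\prod_i\tau_{p_n}(x_i)\Big|\to0 .
\end{equation}
For $k=2$ the same holds with $H_y(x_1,x_2)$ in place of $F\cap E(\bx)$ and a number $c_y$ in place of $\Psi_k(F)$.
\end{proposition}

\begin{proof}
The \emph{mass} of an event depending on $\bx$ is the upper limit in $n$ of its probability, summed against $\prod_i\phi^i_n(x_i)$. Fix $\eps>0$. We find a number $\psi$ for which the left side of \eqref{fact}, with $\psi$ in place of $\Psi_k(F)$, has upper limit at most $C\eps$. We do so for the given family and for family (a) of Lemma \ref{examples} simultaneously. This suffices: family (a) then shows that $\chi(p)^{-k}\sum_\bx\P_p(F\cap E(\bx))$ has a limit $\Psi_k(F)$, which is within $C\eps$ of $\psi$. Since $\phi_n^i\to0$ pointwise, we may ignore tuples $\bx$ that meet any fixed box.

\emph{Step 1: separating the arms.} Let $W$ be a large box containing $o$, $y$ and the bonds on which $F$ depends. Let $G_W$ be the event that no two of the $x_i$ are connected off $W$. It contains $H_y$.

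On $E(\bx)\setminus G_W$, take disjoint arms $\gamma_1,\dots,\gamma_k$ and an occupied path off $W$ between two of the $x_i$. Either some vertex of this path lies on two arms, or two successive visits of the path to $\bigcup_l\gamma_l$ are on different arms. In both cases there are $i\ne j$ and vertices $a\in\gamma_i$, $w\in\gamma_j$ outside $W$ that are connected disjointly from all arms. By BK,
\[
\P_p(E(\bx)\setminus G_W)\le\sum_{i\ne j}\sum_{a,w\notin W}\tau(a)\tau_p(a,x_i)\,\tau(a,w)\,\tau(w)\tau_p(w,x_j)\prod_{l\ne i,j}\tau_p(x_l).
\]
By \eqref{T2} we can fix $W$ so that this event has mass at most $\eps$.

\emph{Step 2: independent copies.} Let $\omega_0,\dots,\omega_k$ be independent with law $\P_{p_n}$. Successively let $K_i$ be the $\omega_i$-cluster of $x_i$ off $W\cup K_1\cup\dots\cup K_{i-1}$; it is empty if $x_i$ lies in that set. Give each bond its state in $\omega_i$, where $K_i$ is the first of these sets that it touches, or its state in $\omega_0$ if it touches none. This is a sequential exploration, so the resulting configuration $\omega$ has law $\P_{p_n}$.

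The nonempty $K_i$ are $\omega$-clusters off $W$, and the $\omega$-occupied bonds touching $K_i$ are $\omega_i$-occupied. Thus $\omega\in G_W$ exactly when all $K_i$ are nonempty. If $\omega\in E(\bx)\cap G_W$ or $\omega\in H_y$, then $W\lr x_i$ in $\omega_i$ for every $i\ge1$. We work on this last event from now on.

\emph{Step 3: localising the $K_i$.} Choose radii $R_0<\dots<R_{k+1}$, with $W\subset B_{R_0}$, such that the following hold outside an event of mass $\eps$.
\begin{enumerate}
\item For distinct $i,j\ge1$, no vertex outside $B_{R_0}$ lies both on a self-avoiding $\omega_i$-path from $W$ to $x_i$ and in the $\omega_j$-cluster of $x_j$.
\item The $\omega_0$-clusters that meet $W$ lie in $B_{R_0}$.
\item For $i\ge1$ and $0\le l\le k$ there is a set $C_i^l$ with $B_{R_l}\subset C_i^l\subset B_{R_{l+1}}$ that is left by exactly one $\omega_i$-occupied bond, and this bond lies in $B_{R_{l+1}}$.
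\end{enumerate}
If (1) fails at $w$, then $\{W\lr w\}\circ\{w\lr x_i\}$ occurs in $\omega_i$, and $\{W\lr a\}\circ\{a\lr x_j\}\circ\{a\lr w\}$ occurs in $\omega_j$ for some $a$. So \eqref{T2} gives (1) for large $R_0$. Item (2) follows from \eqref{known}, and (3) from Proposition \ref{onearm}. We choose the sets $C^l_i$ by a fixed rule.

Let $\{a,b\}$ be the occupied bond leaving $C_i^l$, with $a\in C^l_i$. A self-avoiding $\omega_i$-path from $W$ to $x_i$ crosses it and then stays outside $C_i^l$. By (1) its remainder avoids $K_1,\dots,K_{i-1}$, so $b\in K_i$. Hence $\omega\in G_W$, and $K_i\cap C_i^l$ is the $\omega_i$-cluster of $a$ inside $C_i^l$ off $W\cup K_1\cup\dots\cup K_{i-1}$. Therefore $K_i\cap B_{R_l}$ is determined by $\omega_i|_{R_{l+1}}$ and the sets $K_j\cap B_{R_{l+1}}$, $j<i$. Put $R=R_{k+1}$. By induction, all the sets $K_i\cap B_{R_1}$, and hence $\omega$ inside $B_{R_1}$, are given by a function of $(\omega_0|_R,\dots,\omega_k|_R)$ that does not depend on $\bx$ or $n$.

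\emph{Step 4: localising the event.} Let $\{a_i,b_i\}$ be the occupied bond leaving $C_i^0$, with $b_i\notin C^0_i$, and put $U_i=K_i\setminus C_i^0$. The sets $U_i$ are disjoint and miss $W$. Each $U_i$ contains an $\omega$-occupied path from $b_i$ to $x_i$, and no $\omega$-occupied bond other than $\{a_i,b_i\}$ leaves it. So we may replace each $x_i$ by $b_i$ in $E(\bx)$ and in $H_y$.

Consider a self-avoiding $\omega$-path from $W$ to $W\cup\{b_1,\dots,b_k\}$. Each of its vertices is some $b_j$, or lies in some $K_j\cap C_j^0$, or is connected to $W$ in $\omega_0$. So the path stays in $B_{R_1}$. By Step 3, the indicator of $F\cap E(\bx)$, or of $H_y$, agrees outside an event of mass $\eps$ with a fixed $\{0,1\}$-valued function of $(\omega_0|_R,\dots,\omega_k|_R)$.

Let $\psi$ be the integral of this function under $\P\otimes\M(\,\cdot\,,W\lr\infty)^{\otimes k}$. Apply Proposition \ref{onearm}(ii), with $S=W$ and trivial $G$, to each of the $k$ factors. This gives the claim.
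\end{proof}

\section{Convergence of the limit}\label{s:conv}

\subsection{Positivity of the normalisation}
Write $\Psi_k$ for the value of $\Psi_k(\cdot)$ on the sure event.

\begin{lemma}\label{pos}
If $k\le\Delta$, then $\Psi_k>0$.
\end{lemma}

\begin{proof}
By \eqref{known} there are $v_1,\dots,v_k\ne o$ with $\sum_{j<i}\nabla(v_i-v_j)\le\frac12$. Explore their clusters successively in independent configurations, each off the previous clusters. Bounding collisions as for item (1) above gives
\[
\sum_\bx\P_p\big(\{v_1\lr x_1\}\circ\dots\circ\{v_k\lr x_k\}\big)\ge\chi(p)^k\Big(1-\sum_{j<i}\nabla(v_i-v_j)\Big)\ge\tfrac12\chi(p)^k .
\]

The graph of all bonds has one end, since \eqref{tri} fails for finite range in $d=1$. So any cut with finitely many bonds has a finite side. The $\Delta$ disjoint rays $w,w+y,w+2y,\dots$ from a vertex $w$ on that side all cross the cut. By Menger's theorem there is therefore a finite set $\mathcal B$ of bonds containing, for each $i$, $k$ disjoint paths from $o$ to $v_i$.

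Suppose that $\mathcal B$ is occupied and that the disjoint connections $v_i\lr x_i$ occur. Let $U\ni o$ miss $m$ of the $x_i$. If $U$ contains every $v_i$, then $m$ of these connections leave $U$. Otherwise $k$ bonds of $\mathcal B$ leave $U$. So $E(\bx)$ occurs, again by Menger's theorem. Harris' inequality gives $\Psi_k\ge\frac12\P(\mathcal B\text{ is occupied})$.
\end{proof}

\subsection{Convergence of conditional probabilities}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Pk(F)=\Psi_k(F)/\Psi_k$. Proposition \ref{karm} with Lemma \ref{examples}(a) gives the limit in (i). These limits are consistent, so they define a probability measure.

By BK, $\Psi_k(\{u,v\}\text{ is occupied})\le3^kp_cD(v-u)$, so the limit is locally finite. Step 4 above shows that, with probability arbitrarily close to one, there are $k$ disjoint paths from $o$ to the complement of an arbitrarily large box $B_{R_0}$. By compactness there are $k$ disjoint infinite paths.

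For (ii), note that finite range implies \eqref{reg} by Theorem \ref{two}. Lemma \ref{examples}(b) with $p_n=p_c$ and Proposition \ref{karm} give
\[
\P(F\cap E(\bx))=\Psi_k(F)\prod_i\tau(x_i)+o\Big(\prod_it(|x_i|)\Big)=(\Psi_k(F)+o(1))\prod_i\tau(x_i).
\]
With Lemma \ref{pos} this proves convergence.

Proposition \ref{onearm}(ii) with $S=\{o\}$ identifies $\Piic$ as $\M(\,\cdot\,,o\lr\infty)$. It also gives
\[
\P(F,G_x,o\lr x)=\Piic(F)\,\P(G_x,o\lr x)+o(\tau(x)).
\]
Since $\P(G_x,o\lr x)=\P(G,o\lr-x)=(\Piic(G)+o(1))\tau(x)$, property \eqref{B} follows.
\end{proof}

\section{A framework for identifying limits}\label{s:arm}

\subsection{Arm measures}

\begin{definition}
An \emph{arm measure} is a measure $M$, carried by the configurations that have an infinite cluster, with two properties. First, $h_M(v)=M(v\lr\infty)$ is bounded in $v$. Second, for every finite set $\mathcal B$ of bonds, $M$ is the product of $\P$ on $\mathcal B$ and a measure on the other bonds.
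\end{definition}

Arm measures are $\sigma$-finite. We record three consequences of the product property.

\smallskip
\noindent(M1) If $A$ is the event that some path from a given family of finite paths is occupied, then
\[
M(A\circ\{v\lr\infty\})\le\P(A)h_M(v).
\]
To see this, keep only the paths inside a finite $\mathcal B$, condition on the other bonds, apply BK, and let $\mathcal B$ grow. Harris' inequality transfers in the same way. In particular $h_M(v)\le C_yh_M(v+y)$ for all $v$.

\smallskip
\noindent(M2) Almost everywhere, every finite $S$ lies in a finite set left by at most one occupied bond. Otherwise Menger's theorem and compactness give two disjoint infinite paths from $S$. By (M1) this has measure at most $\P(S\lr B_R^c)\sum_{v\in S}h_M(v)$, which vanishes as $R\to\infty$.

\smallskip
\noindent(M3) If $U$ is finite, then the bonds touching $U$ have law $\P$ under $M(\,\cdot\mid v\lr\infty\text{ off }U)$. On $\{o\lr\infty\}$, given $\cC(o)$, the bonds not touching $\cC(o)$ have law $\P$. It suffices to check both statements on finitely many bonds, where they follow from the product property.

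\begin{lemma}\label{compact}
Fix a target sequence and a cylinder event $G$, and put
\[
M_n^S=\sum_x\phi_n(x)\,\P_{p_n}(\,\cdot\,,S\lr x,G_x).
\]
Every subsequence has a further subsequence, and an arm measure $M$, such that $M^S_n\to M(\,\cdot\,,S\lr\infty)$ for all finite $S$. The convergence is in total variation for the law of each $\omega|_R$.
\end{lemma}

\begin{proof}
The total mass of $M^S_n$ is at most $\sum_{v\in S}h_n(v)$. If $S\lr x$ and $\{u,u+y\}$ is occupied, then $S\cup\{u,u+y\}$ is connected to $x$ without this bond. So the $M_n^S$-measure of having an occupied bond at $u$ longer than $L$ is at most
\[
\sum_{|y|>L}p_cD(y)\Big(h_n(u+y)+\sum_{v\in S\cup\{u\}}h_n(v)\Big).
\]
By \eqref{T1} each $\omega|_R$ is therefore tight. A diagonal argument gives limits $M^S$, which increase with $S$.

Since $M_n^S(S\not\lr B_R^c)\le\sum_{x\in B_R}\phi_n(x)\to0$, the measure $M^S$ is carried by $\{S\lr\infty\}$. If $S\subset S'$, then BK gives
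\[
(M_n^{S'}-M_n^S)(S\lr B_R^c)\le\P(S\lr B_R^c)\sum_{v\in S'}h_n(v).
\]
Letting $n\to\infty$ and then $R\to\infty$ shows that $M^{S'}$ restricted to $\{S\lr\infty\}$ is $M^S$. So the $M^S$ are restrictions of one measure $M$, and $h_M$ is bounded by \eqref{T1}. For all but finitely many $x$, the event $\{S\lr x\}\cap G_x$ does not depend on the bonds inside $S$. This gives the product property.
\end{proof}

Apply the lemma with $\phi_n\equiv1/\chi(p_n)$ and trivial $G$. We obtain a translation invariant arm measure $\M$ with $h_\M\equiv1$, which we now fix.

\subsection{Overlap of two arm measures}

\begin{lemma}\label{overlap}
Let $M\ne0$ and $M'$ be arm measures with $h_M\le C_1h_{M'}$ for some $C_1\ge1$. Then $M$ and $M'$ are not mutually singular.
\end{lemma}

\begin{proof}
Scale both measures so that $h_M,h_{M'}\le1$. Let $\rho(\cdot,\cdot)$ be the graph distance along occupied bonds, and put $\Gamma_N=\sum_u\P(\rho(o,u)\le N)$. Thinning a geodesic gives $\Gamma_N\le(p_c/p)^N\chi(p)$ for $p<p_c$, as in \cite{S}. With $p=p_cN/(N+1)$ and \eqref{known} we get $\Gamma_N\le C_0N$.

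Put $\beta=\sup h_M/(4C_1)>0$, and choose $z\ne o$ with $C_0\nabla(z)\le\beta$. Translating both measures, we may assume that $h_M(z)\ge2C_1\beta$. Fix a self-avoiding path of bonds $o=y_0,\dots,y_m=z$, and let $c_z>0$ be the $\P$-probability that it is occupied.

\emph{The overlap.} By (M2), on $\{o\lr\infty\}$ this connection has infinitely many pivotal bonds. Let $\eta_n=(K,u,v)$ record the $n$-th of them, oriented as $(u,v)$, and the finite cluster $K$ of $o$ that remains when it is removed. Each $\eta_n$ determines the earlier ones, and by (M2) together they determine $\cC(o)$. Let
\[
O_n=\sum_\eta M(o\lr\infty,\eta_n=\eta)\wedge M'(o\lr\infty,\eta_n=\eta).
\]
If $M\perp M'$, then by (M3) the two laws of $\cC(o)$ on $\{o\lr\infty\}$ are singular, and $O_n\to0$ by martingale convergence. We show that this does not happen.

Put $X_M(K,v)=M(v\lr\infty\text{ off }K)$ and $X=X_M\wedge X_{M'}$. Let $K$ be a finite connected graph containing $o$ and $u$, let $v\notin K$, and write $p_{uv}=p_cD(v-u)$. Let $n-1$ be the number of pivotal bonds between $o$ and $u$ in $K$. Then (M3) gives
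\[
M\big(o\lr\infty,\eta_n=(K,u,v)\big)=\frac{p_{uv}}{1-p_{uv}}\,\P(\cC(o)=K)\,X_M(K,v).
\]
There are at most $\rho(o,u)$ such pivotal bonds. Writing $\cC=\cC(o)$ under $\P$, we obtain
\begin{equation}\label{ov1}
\sum_{n\le2N+1}O_n\ge\E\sum_{u,v}I[\rho(o,u)\le2N]\,p_{uv}X(\cC,v).
\end{equation}

\emph{Local modification.} Let $\rho(o,u)\le N$. Call $u$ \emph{bad} if some $u+y_j$ lies in $\cC$ and has $\rho(o,u+y_j)>2N$. Suppose that $u$ is not bad and $u+z\notin\cC$. Let $j$ be the last index with $u+y_j\in\cC$. By Harris' inequality for $M$ and for $M'$, the pair $(u+y_j,u+y_{j+1})$ contributes at least $c_zX(\cC,u+z)$ to \eqref{ov1}. Each pair arises from at most $m$ vertices $u$. Since $X\le1$, and $X(\cC,v)=0$ for $v\in\cC$,
\begin{equation}\label{ov2}
\frac m{c_z}\sum_{n\le2N+1}O_n\ge\E\sum_uI[\rho(o,u)\le N]\,X(\cC,u+z)-\E\,\#\{\text{bad }u\}.
\end{equation}

\emph{Estimates.} An infinite path from $v$ either avoids $\cC$ or passes through some $w\in\cC$. So (M1), applied to both measures, gives
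\[
X(\cC,v)\ge\frac{h_M(v)}{C_1}-\sum_{w\in\cC}\tau(v,w).
\]
Applying (M1) to the first $N$ vertices of an infinite path from $z$ gives
\[
\sum_u\P(\rho(o,u)\le N)\,h_M(u+z)\ge Nh_M(z)\ge2C_1\beta N .
\]
Let $a$ be the first vertex at which a path from $w$ meets a geodesic from $o$ to $u$. Then BK gives
\[
\P(\rho(o,u)\le N,\ w\in\cC)\le\sum_a\P(\rho(o,a)\le N)\,\tau(a,u)\tau(a,w).
\]
Multiplying by $\tau(u+z,w)$ and summing over $u$ and $w$ yields at most $\Gamma_N\nabla(z)\le\beta N$.

If $u$ is bad, the same decomposition with $w=u+y_j$ has a self-avoiding path from $a$ to $w$ of length greater than $N$. Let $\tau^{>N}(w-a)\le\tau(w-a)$ be the probability that such a path exists. It tends to zero, because critical clusters are finite. By dominated convergence,
\[
\E\,\#\{\text{bad }u\}\le\Gamma_N\sum_{j\le m}\sum_u\tau(u)\,\tau^{>N}(u+y_j)=o(N).
\]
Hence the right side of \eqref{ov2} is at least $\beta N-o(N)$, and $O_n\not\to0$.
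\end{proof}

\subsection{The Liouville theorem}

\begin{theorem}\label{liouville}
Every arm measure is a constant multiple of $\M$.
\end{theorem}

\begin{proof}
A \emph{tail} set or function is one that is unaffected by changing finitely many bonds. The restriction of an arm measure to a tail set is an arm measure. For arm measures $M,M'$, the product property shows that $dM/d(M+M')$ has a version not depending on any prescribed finite set of bonds. Taking an upper limit gives a tail version. So the singular part of $M$ with respect to $M'$ is an arm measure, and Lemma \ref{overlap} yields
\begin{equation}\label{ac}
h_M\le C_1h_{M'}\quad\Longrightarrow\quad M\ll M' .
\end{equation}
In particular, every arm measure has a tail density with respect to $\M$. It remains to show that tail sets are trivial for $\M$.

Let $A$ be a tail set, and let $\M_A$ be the restriction of $\M$ to $A$. Its translate by $y$ is $\M_{A+y}$, and by (M1)
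\[
h_{\M_{A+y}}(v)=h_{\M_A}(v-y)\le C_yh_{\M_A}(v).
\]
So \eqref{ac} gives $\M((A+y)\setminus A)=0$ for every $y$. Thus $\M_A$ and $\M_{A^c}$ are translation invariant, and their functions $h$ are constant. They are mutually singular, so by Lemma \ref{overlap} one of them is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onearm}]
Part (i) is (M2). For (ii), every limit in Lemma \ref{compact} equals $c\M$, where $c$ is the limit of $\sum_x\phi_n(x)\P_{p_n}(o\lr x,G_x)$. So for fixed $\eta$, the sum over $x$ in (ii) tends to zero if the absolute value is omitted. Setting $\phi_n$ to zero on any set of vertices gives another target sequence. Keeping only the $x$ with a positive summand, and then only those with a negative one, restores the absolute value. Tightness of $\omega|_R$ allows us to sum over $\eta$.
\end{proof}

\section{Bounding the two-point function in terms of the triangle diagram}\label{s:two}

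Throughout this section $D$ has finite range. For $p<p_c$ the function $\tau_p$ decays exponentially \cite{G}, which justifies differentiating the sums below. Its Fourier transform is nonnegative \cite{AN}.

\subsection{A differential equation}
Russo's formula reads
\begin{equation}\label{russo}
\partial_p\tau_p(x)=\sum_{u,y}\frac{D(y)}{1-pD(y)}\,\P_p\big(H_y(-u,x-u)\big).
\end{equation}
For $p\ge p_c/2$, the BK and Harris inequalities give $\P_p(H_y(x_1,x_2))\le C\tau_p(x_1)\tau_p(x_2)$. Proposition \ref{karm} with Lemma \ref{examples}(a) gives
\[
\|\partial_p\tau_p-\kappa\,\tau_p*\tau_p\|_1=o(\chi^2),\qquad\kappa=\sum_y\frac{c_yD(y)}{1-p_cD(y)} .
\]
Hence $(1/\chi)'\to-\kappa$, so that $1/((p_c-p)\chi(p))\to\kappa$. By \eqref{known}, $\kappa>0$.

We use $s=\log\chi(p)$ as the parameter, always assumed large, and a dot for $d/ds$. Define probability measures $\mu_s=\tau_p/\chi(p)$ and $\pi_s=\partial_p\tau_p/\chi'(p)$, and write $\xi_s=\xi(p)$. For a constant $K$ we then have
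\begin{equation}\label{ode}
\dot\mu_s=\pi_s-\mu_s,\qquad\pi_s\le K\mu_s*\mu_s,\qquad\eps_s:=\|\pi_s-\mu_s*\mu_s\|_1\to0 .
\end{equation}
Proposition \ref{onearm} with $S=\{v\}$ also gives
\begin{equation}\label{shift}
\|\mu_s-\mu_s(\cdot-v)\|_1\to0\qquad\text{for every }v .
\end{equation}

\begin{lemma}\label{moments}
Let $m_n=\sum_x|x|^n\mu_s(x)$. Then $m_n\le C_n\xi_s^n$ for every $n$, and $\frac d{ds}\log\xi_s\to\frac12$.
\end{lemma}

\begin{proof}
It suffices to treat $n>2d(5K+1)$, with $n\ge4$. Let $X,X'$ be independent with law $\mu_s$. We have
\[
|X+X'|^n\le2|X|^n+2|X'|^n+C_n|X|^{n/2}|X'|^{n/2}.
\]
By Cauchy--Schwarz and Chebyshev, $m_{n/2}\le(\lambda\xi)^{n/2}+m_n^{1/2}/\lambda$ for any $\lambda>0$. Taking $\lambda$ large and using \eqref{ode} gives
\[
\dot m_n\le5Km_n+C_n\xi^n .
\]
Since $\mu_s$ is centred, Cauchy--Schwarz also gives
\begin{equation}\label{m2}
|\dot m_2-m_2|=\Big|\sum_x|x|^2(\pi_s-\mu_s*\mu_s)(x)\Big|\le C\eps_s^{1/2}m_4^{1/2}\le C\eps_s^{1/2}m_n^{2/n}.
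\end{equation}
So $r=m_n/\xi^n$ satisfies
\[
\frac d{ds}\log r\le5K+\frac{C_n}r-\frac n2\big(1-C\eps_s^{1/2}r^{2/n}\big).
\]
For large $s$ this is negative when $r=C_n$. It therefore suffices to show that $r<C_n$ at arbitrarily large times. Otherwise $\xi^n\le m_n\le Ce^{(5K+1)s}$. But $\mu_s\le e^{-s}$ forces $\xi\ge ce^{s/d}$, which contradicts the choice of $n$. The last claim now follows from \eqref{m2}.
\end{proof}

By the lattice symmetries, the lemma implies
\begin{equation}\label{taylor}
\hat\mu_s(\theta)=1-\frac{\xi_s^2|\theta|^2}{2d}+O(\xi_s^4|\theta|^4).
\end{equation}

\subsection{A local limit theorem}
Let $g$ be the positive radial probability density on $\mathbb R^d$ with $\hat g(\zeta)=(1+|\zeta|^2/2d)^{-1}$.

\begin{lemma}\label{llt}
For every $\delta>0$ there is $K_\delta$ such that, for large $s$, we can write $\mu_s=a_s+b_s$ with $|a_s|\le K_\delta\xi_s^{-d}$ and $\|b_s\|_1\le\delta$. The functions $z\mapsto\xi_s^d\mu_s(\lfloor\xi_sz\rfloor)$ converge to $g$ in $L^1(\mathbb R^d)$. Moreover $d\ge6$.
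\end{lemma}

\begin{proof}
\emph{Low frequencies.} The equation $\dot\nu=\nu*\nu-\nu$ with $\nu_0=\mu_s$ has the solution
\[
\nu_T=\sum_{n\ge1}e^{-T}(1-e^{-T})^{n-1}\mu_s^{*n}.
\]
By \eqref{ode} and Gronwall's lemma, $\|\mu_{s+T}-\nu_T\|_1\to0$ as $s\to\infty$ for fixed $T$. We have $\hat\nu_T=\hat\mu_s/(\hat\mu_s+e^T(1-\hat\mu_s))$. Insert \eqref{taylor} at $\theta=\zeta/\xi_{s+T}$, and let first $s$ and then $T$ tend to infinity. This gives $\hat\mu_s(\zeta/\xi_s)\to\hat g(\zeta)$, locally uniformly.

\emph{High frequencies.} We claim that for each $\eta\in(0,\frac12)$ there is $\lambda$ such that, for large $s$,
\begin{equation}\label{high}
|\hat\mu_s(\theta)|\le\eta\qquad\text{for all }\theta\in[-\pi,\pi]^d\text{ with }|\theta|\ge\lambda/\xi_s .
\end{equation}
Choose $\lambda$ and $s_0$ so that, for $s\ge s_0$, we have $\eps_s<\eta/2$ and the bound holds on the sphere $|\theta|=\lambda/\xi_s$. For fixed $\theta$, the function $u=\hat\mu_s(\theta)$ satisfies $|\dot u-u^2+u|\le\eps_s$, so it cannot leave $[-\eta,\eta]$ after time $s_0$. This covers $\lambda/\xi_s\le|\theta|\le\lambda/\xi_{s_0}$. On $|\theta|\ge\lambda/\xi_{s_0}$, \eqref{shift} shows that $\hat\mu_s\to0$ uniformly.

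\emph{The decomposition.} Let $\delta\le\frac14$ and $e^{-T}=\delta/8$. Start with $a_s=\mu_s$ and $b_s=0$ on an interval $[s_1,s_1+T)$, with $s_1$ large. The terms $n\ge3$ of $\nu_T$ sum to $\nu'*\mu_s^{*3}$ for a sub-probability measure $\nu'$. Moreover $\mu_s^{*2}=b_s*b_s+(\mu_s+b_s)*a_s$. Define recursively
\[
a_{s+T}=\nu'*\mu_s*(\mu_s+b_s)*a_s,\qquad b_{s+T}=\mu_{s+T}-a_{s+T}.
\]
Then $\|b_{s+T}\|_1\le2e^{-T}+\delta^2+o(1)\le\delta$. Also $|\hat a_s|\le2$ and $|\hat a_{s+T}|\le2|\hat\mu_s||\hat a_s|$, so \eqref{high} gives
\[
\int|\hat a_{s+T}|\le2\eta\int|\hat a_s|+4(2\lambda/\xi_s)^d .
\]
Take $\eta=e^{-dT/2}/8$. Since $\xi_{s+T}/\xi_s\to e^{T/2}$, the quantity $\xi_s^d\int|\hat a_s|$ stays bounded. This is the first claim.

Using $|\hat a_{s+T}|\le2|\hat\mu_s||\hat a_s|$ and \eqref{high} once more, $\xi_s^d\int_{|\theta|\ge\lambda'/\xi_s}|\hat a_s|$ is small for large $\lambda'$, uniformly in large $s$. So the rescaled $a_s$ are bounded and asymptotically equicontinuous. As $\delta$ is arbitrary and the rescaled $\mu_s$ are tight, the latter are relatively compact in $L^1$. The low frequencies identify the limit as $g$.

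Finally, $\hat\mu_s\ge0$ and \eqref{taylor} give $\nabla(o)\ge\chi^3\mu_s^{*3}(o)\ge c\chi^3\xi^{-d}$. Since $\xi=\chi^{1/2+o(1)}$, this forces $d\ge6$.
\end{proof}

\subsection{Pointwise asymptotics}
Define $s(r)$ by $\xi_{s(r)}=r$, and put $t(r)=e^{s(r)}r^{-d}$. By Lemma \ref{moments}, $t$ is regularly varying with index $2-d$.

\begin{lemma}\label{pointwise}
There is $c_d\in(0,\infty)$ such that $\tau(x)\sim c_d\,t(|x|)$.
\end{lemma}

\begin{proof}
\emph{Upper bound.} Let $\langle x\rangle=1+|x|$, fix $\gamma>d-2$, and put $\Phi(s)=\sup_x\langle x\rangle^\gamma\tau_p(x)$. We have $\frac d{ds}\tau_p=e^s\pi_s$. By \eqref{ode} and Lemmas \ref{moments} and \ref{llt},
\[
\langle x\rangle^\gamma e^s\pi_s(x)\le2^{\gamma+1}K\sum_y\langle y\rangle^\gamma\tau_p(y)\,(|a_s|+|b_s|)(x-y)\le2^{\gamma+1}K\delta\,\Phi(s)+C_\delta e^s\xi_s^{\gamma-d}.
\]
The logarithmic derivative of $e^s\xi_s^{\gamma-d}$ tends to $1+(\gamma-d)/2>0$. Choose $\delta$ so that $2^{\gamma+1}K\delta$ is smaller than this limit. Gronwall's lemma then gives $\Phi(s)\le Ce^s\xi_s^{\gamma-d}$, that is,
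\begin{equation}\label{mubd}
\mu_s(x)\le C_\gamma\,\xi_s^{-d}\,(\xi_s/\langle x\rangle)^\gamma\qquad\text{for every }\gamma>d-2 .
\end{equation}
Convolve the bound for $\gamma=d-\frac32$ with itself. Also use $\mu_s*\mu_s(x)\le2\sup_{|y|\ge|x|/2}\mu_s(y)$ with $\gamma=d+1$. We get
\[
\pi_s(x)\le C\xi_s^{-d}\min\big\{(\xi_s/\langle x\rangle)^{d-3},(\xi_s/\langle x\rangle)^{d+1}\big\}.
\]
Fix $s_0$, corresponding to $p_0$, beyond which these bounds hold and $\frac d{ds}\log\xi_s\ge\frac5{12}$. For $s=s(|x|)+v\ge s_0$ we obtain $e^s\pi_s(x)\le Ce^{-|v|/4}t(|x|)$. Now
\begin{equation}\label{int}
\tau(x)=\tau_{p_0}(x)+\int_{s_0}^\infty e^s\pi_s(x)\,ds,
\end{equation}
and the first term decays exponentially. Hence $\tau(x)\le Ct(|x|)$.

\emph{The limit.} Lemma \ref{examples}(b) now applies. Fix $v$, let $s=s(|x|)+v$, and let $|x|\to\infty$. Consider the $u$ in \eqref{russo} for which $|u|$ and $|x-u|$ both lie in $[\delta|x|,|x|/\delta]$. Uniformly over these, Proposition \ref{karm} gives
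\[
\P_p\big(H_y(-u,x-u)\big)=c_y\tau_p(u)\tau_p(x-u)+o\big(t(|x|)^2\big).
\]
The errors sum to $o(\chi^2\xi_s^{-d})$. By \eqref{mubd}, the other $u$ contribute at most $\chi^2\xi_s^{-d}$ times a factor that vanishes with $\delta$, both to \eqref{russo} and to $\tau_p*\tau_p(x)$. So $\pi_s(x)=\mu_s*\mu_s(x)+o(\xi_s^{-d})$.

By Lemma \ref{llt} and \eqref{mubd}, $\xi_s^d\,\mu_s*\mu_s(x)\to(g*g)(e^{-v/2}e_1)$. Dominated convergence in \eqref{int} proves the lemma, with
\[
c_d=\int_{\mathbb R}e^{(1-d/2)v}\,(g*g)(e^{-v/2}e_1)\,dv .\qedhere
\]
\end{proof}

This proves the first part of Theorem \ref{two}, with $\ell(\xi_s)=c_d\,e^s/\xi_s^2$.

\subsection{Removing the slowly varying factor}
From now on $d>6$. Fix a large radius $\rho$. The \emph{view} $V_x$ is the cluster of $x$ in the configuration restricted to $x+B_\rho$, taken as a graph and translated by $-x$. For views $A,A'$ and $D(y)>0$, let $I_y^\rho(A,A')$ be the indicator that $A'+y$ contains a path from $y$ to $B_{\rho/2}^c$ avoiding the vertices of $A$.

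Let $\omega_1,\omega_2$ be independent with law $\P_p$, and let $\cC_1$ be the $\omega_1$-cluster of $o$. Define a measure $\mathbf Q$ of mass $\chi^2$ on $(\omega_1,\omega_2,x_1,x_2)$ by restricting to $\{x_1\in\cC_1,\ y\lr x_2\text{ in }\omega_2\}$ and summing over $x_1,x_2$. Exploring the cluster of $o$ first identifies $H_y(x_1,x_2)$ with the event $H=\{y\lr x_2\text{ in $\omega_2$ off }\cC_1\}$.

\begin{lemma}\label{junction}
For some $c>0$, the indicator of $H$ equals $I^\rho_y(V_o(\omega_1),V_y(\omega_2))$ outside a set of $\mathbf Q$-measure at most $C\chi^2(\rho^{-c}+\rho^d/\chi)$.
\end{lemma}

\begin{proof}
Put $r=\rho^{1/(8d)}$. We discard three events.

First, $x_1$ or $x_2$ lies in $B_{2\rho}$. This has measure at most $C\rho^d\chi$.

Second, a self-avoiding $\omega_2$-path from $y$ to $x_2$ meets $\cC_1\setminus B_r$. By BK, Lemma \ref{pointwise} and $d\ge7$, this has measure at most
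\[
\chi^2\sum_{w\notin B_r}\tau(y,w)(\tau*\tau)(w)\le C\chi^2r^{-1/2}.
\]

Third, some $\omega_i$ has two disjoint paths from $B_r$ to $B_{\rho/2}^c$. Follow a path from $x_i$ until it meets one of them or $B_r$. This shows that $\{B_r\lr x_i\}\circ\{B_r\lr B_{\rho/2}^c\}$ occurs. By \eqref{known}, the measure is at most $C\chi^2r^{2d}\rho^{-1/2}$.

On the remaining event, Menger's theorem gives sets $C_i$ with $B_r\subset C_i\subset B_{\rho/2}$, each left by a single $\omega_i$-occupied bond. In particular $\cC_1\cap B_r\subset V_o(\omega_1)\subset\cC_1$. If $H$ occurs, an initial piece of the connection shows that $I_y^\rho=1$. Conversely, if $I^\rho_y=1$, follow the given path through the bond leaving $C_2$, and continue to $x_2$ outside $C_2$. The resulting self-avoiding path avoids $\cC_1\cap B_r$. It also avoids $\cC_1\setminus B_r$, because the second event was discarded. So $H$ occurs.
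\end{proof}

\begin{lemma}\label{constant}
The ratio $\xi(p)^2/\chi(p)$ has a positive finite limit as $p\uparrow p_c$.
\end{lemma}

\begin{proof}
Fix $q$ close to $p_c$. Put $\Lambda=\chi(q)$, $\rho=\Lambda^{1/(2d)}$ and $N=\Lambda^\beta$, where $\beta>0$ is a small constant.

\emph{Step 1: a matrix equation.} Define matrices indexed by views,
\[
T_p(x)_{AA'}=\P_p(o\lr x,\,V_o=A,\,V_x=A'),\qquad J(y)_{AA'}=\frac{D(y)}{1-p_cD(y)}\,I^\rho_y(A,A').
\]
Write $\|\cdot\|_\Sigma$ for the sum of the absolute values of all entries, summed also over $x$ where there is one. We claim that
\begin{equation}\label{ric}
\|\partial_pT_p-T_p*J*T_p\|_\Sigma\le C\chi(p)^2\Lambda^{-c}\qquad\text{for }q\le p<p_c .
\end{equation}
The bonds inside $B_\rho$ or $x+B_\rho$ contribute at most $C\rho^d\chi$ in total, both to $\partial_pT_p$ and to \eqref{russo}. Every other bond contributes its term in \eqref{russo}, with the two end views prescribed.

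Represent these terms by $\omega_1,\omega_2$ as above. The view at $x_1$ is its view in $\omega_1$. The view at $x_2$ is its view in $\omega_2$ unless $\cC_1$ meets $x_2+B_\rho$, and by BK this has $\mathbf Q$-measure at most $|B_\rho|\nabla(o)\chi$. Now apply Lemma \ref{junction}. Replacing $p$ by $p_c$ in the prefactor costs $O(\chi)$. This proves \eqref{ric}.

Fix a Fourier variable $\theta$, and put $z=(p-q)\Lambda$. By \eqref{known}, $z\le z_0$ for a constant $z_0$. The matrix
\[
S_p=\hat T_q\big(1-(p-q)\hat J\hat T_q\big)^{-1}
\]
solves $\partial_pS=S\hat JS$ with $S_q=\hat T_q$. The entries of $\hat J$ are bounded, so $\|X\hat JY\|_\Sigma\le C\|X\|_\Sigma\|Y\|_\Sigma$. Recall that $ds\asymp\chi\,dp$. As long as $\|\hat T_p-S_p\|_\Sigma\le\Lambda$, \eqref{ric} gives
\[
\frac d{ds}\|\hat T_p-S_p\|_\Sigma\le C\|\hat T_p-S_p\|_\Sigma+C\chi\Lambda^{-c}.
\]
For $\chi(p)\le3N\Lambda$, Gronwall's lemma bounds this norm by $CN^C\Lambda^{1-c}$, which is less than $\Lambda$ if $\beta$ is small. So $S_p$ stays finite in this range, and $\hat\tau_p(\theta)$ differs from the sum of the entries of $S_p$ by at most $\Lambda$.

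\emph{Step 2: a spectral gap.} Under the probability measure $\Lambda^{-1}\sum_x\P_q(\,\cdot\,,o\lr x)$ on pairs $(\omega,x)$, the views $V_o$ and $V_x$ have a common law $\alpha$. On $L^2(\alpha)$ define $\sT_\theta$ by letting $\langle f,\sT_\theta f'\rangle$ be the expectation of $\overline{f(V_o)}\,e^{i\theta\cdot x}f'(V_x)$. Then $\|\sT_\theta\|\le1$. Let $\sJ_\theta$ be the operator with kernel $\hat J(\theta)$ with respect to $\alpha$. The entries of $S_p$ sum to $\Lambda G_\theta(z)$, where
\[
G_\theta(z)=\langle1,\sT_\theta(1-z\sJ_\theta\sT_\theta)^{-1}1\rangle .
\]
Let $\Pi$ be the projection onto constants, and put $\sR_\theta=\sT_\theta-\Pi$.

We claim that $\|\sJ_0\sR_0\sJ_0\|\to0$ as $q\uparrow p_c$. Let $\sJ'$ be the analogue of $\sJ_0$ built from views of a fixed radius $\rho_0$; these are functions of the views of radius $\rho$. Lemma \ref{junction}, applied at both radii, bounds the Hilbert--Schmidt norm of $\sJ_0-\sJ'$ by $C\rho_0^{-c/2}+o(1)$. By Proposition \ref{onearm}(ii), the two views of radius $\rho_0$ are asymptotically independent, so $\|\sJ'\sR_0\sJ'\|\to0$. Letting $\rho_0\to\infty$ proves the claim.

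Put $h=|\theta|\xi(q)$. By Cauchy--Schwarz, $\sT_\theta-\sT_0$ has norm at most $h$ from $L^2$ to $L^1$ and from $L^\infty$ to $L^2$. The kernel of $\sJ_\theta$ is bounded and differs from that of $\sJ_0$ by $O(h)$. Also $\sR_01=\sR_0^*1=0$. Hence
\[
\|\sJ_\theta\sR_\theta-\sJ_0\sR_0\|+\|\sR_\theta1\|_2+\|\sR^*_\theta1\|_2\le Ch .
\]
For small $h$ and $q$ near $p_c$, the operator $(\sJ_\theta\sR_\theta)^2$ thus has small norm. So
\[
\sW_\theta(z)=(1-z\sJ_\theta\sR_\theta)^{-1}\sJ_\theta
\]
is analytic and uniformly bounded on $|z|\le z_0+1$, and $\sW_\theta=\sW_0+O(h)$ there.

Put $Q_\theta(z)=1-z\langle1,\sW_\theta(z)1\rangle$. Expand $G_\theta$ in powers of $z$, substitute $\sT=\Pi+\sR$, and split each product at its factors $\Pi$. This gives the identity of rational functions
\[
G_\theta=\langle1,(\sR+z\sR\sW\sR)1\rangle+\frac{(1+z\langle1,\sR\sW1\rangle)(1+z\langle1,\sW\sR1\rangle)}{Q_\theta},
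\]
where $\sR=\sR_\theta$ and $\sW=\sW_\theta$. Together with Step 1, for $\Lambda\le\chi(p)\le3N\Lambda$,
\begin{equation}\label{pole}
\frac{\hat\tau_p(\theta)}\Lambda=\frac{1+O(h)}{Q_\theta(z)}+O(1).
\end{equation}
By Cauchy's estimate, $|Q_\theta'-Q_0'|\le Ch$ on $[0,z_0]$.

\emph{Step 3: conclusion.} Let $\chi(p)$ and $\chi(p')$ lie in $[N\Lambda,3N\Lambda]$, and take $|\theta|=N^{-1/12}/\xi(p)$. Since $\frac d{ds}\log\xi\ge\frac5{12}$, we have $h\le N^{-1/2}$. Put $f_p=1/\hat\tau_p(\theta)-1/\chi(p)$. By \eqref{taylor},
\[
f_p=\frac{|\theta|^2}{2d}\,\frac{\xi(p)^2}{\chi(p)}\big(1+O(N^{-1/6})\big)\asymp\frac{N^{-7/6}}\Lambda ,
\]
and the same holds for $p'$.

Both $\hat\tau_p(\theta)/\Lambda$ and $\chi(p)/\Lambda$ are of order $N$. So \eqref{pole}, at $\theta$ and at $0$, gives
\[
\Lambda f_p=Q_\theta(z)-Q_0(z)+O(N^{-3/2}),
\]
and likewise for $p'$. By \eqref{known}, the two values of $z$ differ by $O(1/N)$. Hence $\Lambda|f_p-f_{p'}|\le CN^{-3/2}$, and the values of $\xi^2/\chi$ at $p$ and $p'$ have ratio $1+O(N^{-1/6})$.

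Thus $\log(\xi^2/\chi)$ oscillates by at most $Ce^{-cs}$ on $[s,s+1]$ for all large $s$. It therefore converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
The asymptotics of $\chi$ were shown after \eqref{russo}, and $d\ge6$ is in Lemma \ref{llt}. Lemma \ref{pointwise} gives $\tau(x)\sim|x|^{2-d}\ell(|x|)$, with $\ell(\xi(p))=c_d\chi(p)/\xi(p)^2$. For $d>6$, Lemma \ref{constant} gives the limits of $\ell$ and of $(p_c-p)\xi(p)^2$. Conversely, \eqref{A} with $d>6$ implies \eqref{tri} by summation.
\end{proof}

\end{document}
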